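\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,hyperref}
\usepackage{fullpage}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Ht}{\operatorname{ht}}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\begin{document}

\title{Rational curves on very general complete intersections of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X\subset\PP^n$ be a very general complex complete intersection of arbitrary type $(d_1,\dots,d_k)$ with $\sum d_i\geq n+220\sqrt n$. We prove that every rational curve on $X$ is an unobstructed rational normal curve. In particular, the degrees of these curves are bounded, as Voisin conjectured for hypersurfaces. Every subvariety of $X$ is either of general type or covered by rational normal curves, and $X$ is algebraically hyperbolic outside their union. For an $m$-dimensional intersection of $k$ quadrics, the same conclusions hold as soon as $k>m+1+2\sqrt m$.
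\end{abstract}

\maketitle

\section{Introduction}

A dimension count predicts which rational curves lie on a general complete intersection. To show that the predicted curves exist, it is enough to compute the normal bundle of one example. Coskun and Riedl \cite{CR} did this for rational normal curves and found that the normal bundle is balanced under mild hypotheses. Showing that there are no other rational curves is a problem of a different kind, because infinitely many degrees have to be excluded using only finitely many moduli. In this paper we solve that problem for every multidegree whose sum exceeds the general type threshold by $O(\sqrt n)$. We work over $\CC$.

Let $X\subset \PP^n$ be a complete intersection of type $(d_1,\dots,d_k)$, with all $d_i\geq2$, and set
\[ m=n-k\geq 2,\qquad d=\sum d_i,\qquad D=\max d_i,\qquad a=d-n-1 .\]
Thus $X$ has dimension $m$ and $K_X=\OO_X(a)$. Rational curves of degree $e$ on $X$ have expected dimension $m-3-ae$. We call $X$ \emph{very general} if the coefficients of its equations are algebraically independent over $\QQ$. Here is our main result.

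\begin{theorem*}
Let $X$ be very general. Assume that either
\[ d\geq n+220\sqrt n \qquad\text{or}\qquad a>2\sqrt{(D-1)m}. \]
\begin{enumerate}
\item Every rational curve $C\subset X$ is a rational normal curve of degree $e\leq (m-3)/a$, and $H^1(N_{C/X})=0$. In particular, the space of rational curves of degree $e$ is empty or smooth of the expected dimension.
\item Every positive-dimensional subvariety of $X$ is either of general type or covered by these curves. In particular, $X$ contains no curve of geometric genus one.
\item The union $R$ of these curves is closed, and there is an $\epsilon>0$ such that every curve $C\not\subset R$ of geometric genus $g$ satisfies $2g-2\geq\epsilon\deg C$.
\end{enumerate}
\end{theorem*}

The second hypothesis is the better one when the equations have low degree.

\begin{corollary*}
The conclusions of the theorem hold for a very general $m$-dimensional intersection of $k>m+1+2\sqrt m$ quadrics.
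\end{corollary*}

The variety $X$ is of general type exactly when $d\geq n+2$, which for quadrics means $k\geq m+2$. Hence the leading terms in the first hypothesis and in the corollary cannot be improved. Our method does not reach the remaining range, of width $O(\sqrt n)$, and we have not tried to optimize the constant $220$. If all $d_i\geq3$, or if all $d_i=2$, then every degree $e\leq(m-3)/a$ does occur, because the balanced normal bundles of \cite[\S 3, \S 4]{CR} then have no $H^1$.

Clemens \cite{Clemens} and Ein \cite{Ein,Ein2} initiated the study of these questions. Ein's work shows that all subvarieties of $X$ are of general type and that $X$ is algebraically hyperbolic when $d\geq 2n-k+1$. For hypersurfaces, this was refined by Voisin \cite{Voisin}, Pacienza \cite{Pacienza}, and Clemens and Ran \cite{ClemensRan}. Voisin \cite{Voisin2} conjectured that the rational curves on a very general hypersurface of general type have bounded degree. Riedl and Yang \cite{RiedlYang} and Coskun and Riedl \cite{CRclustered} proved this for $d\geq (3n+1)/2$ and $d\geq 3n/2$, respectively, where all the curves are lines. The latter paper also proves (3) for hypersurfaces with $d\geq(3n+2)/2$. For complete intersections, the recent papers \cite{DayRaha,BP,Genus} treat degrees near Ein's bound.

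Parts (2) and (3) identify the exceptional set predicted by Lang \cite{Lang}. General forms of Lang's conjectures have very recently been announced (see \cite[\S1]{GHX} and \cite[Theorem 3.4]{Stable}). We do not use them. Knowing that the rational curves lie in some proper closed subset neither bounds their degrees nor determines the subset.

The proof is based on an inequality with a real parameter. Let $\gamma:C\to X$ be a map of degree $e>0$ from a smooth curve of genus $g$. Write the Harder--Narasimhan slopes of $\gamma^*\Omega_{\PP^n}(1)$, with multiplicity, as $-t_1e,\dots,-t_ne$. The simplest form of the inequality is as follows.

\begin{theorem*}
Let $X$ be very general, let $t>0$, and let $s$ be the number of indices with $t_l\geq t$. Then
\[ \frac{\max(0,2g-2)}{e}\ \geq\ (a-sD)\sum_{l=1}^n\min(t,t_l)-mt .\]
\end{theorem*}

As $t$ decreases, $\sum\min(1,t_l/t)$ increases continuously from $0$ to the dimension of the span of the curve. For a rational curve the inequality forbids an intermediate range of values, so the span must be small.

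Following Clemens, Ein and Voisin, we use the fact that a curve on $X$ deforms with $X$. We also use that any subbundle along the curve deforms with it. Attaching a moving linear space to the curve is an idea from \cite{Pacienza,ClemensRan} and from the scroll method of \cite{CRquintic}; see also \cite{LouZhao}. A related comparison of two bounds on the degree of a moving space of functionals appears in \cite[\S2.1]{GHX}. Here the moving space is chosen by a variable slope cutoff, and we weigh its degree against its rank.

\subsection*{Organization of the paper}
In \S\ref{sec-prelim} we fix notation and recall facts on slopes and heights. In \S\ref{sec-basic} we prove the basic inequality. We apply it to equations of low degree in \S\ref{sec-low} and to arbitrary multidegrees in \S\ref{sec-all}. In \S\ref{sec-final} we deduce the main theorem.

\section{Preliminaries}\label{sec-prelim}

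Throughout, $X=V(f_1,\dots,f_k)$ is very general and $S_j=H^0(\OO_{\PP^n}(j))$.

\subsection*{Test curves}
For a morphism $\gamma:Y\to X$, write $\OO(j)=\gamma^*\OO_X(j)$ and
\[ M_j=\ker\big(S_j\otimes\OO_Y\to\OO(j)\big). \]

\begin{definition}
A \emph{test curve} consists of a smooth variety $Y$, a morphism $\gamma:Y\to X$ and a smooth connected projective curve $C\subset Y$ with $e=\deg\OO(1)|_C>0$, subject to the following condition. For $j\leq D$, the Harder--Narasimhan filtration of $M_j|_C$ extends to a filtration of $M_j$ by subbundles on $Y$. We let $\kappa e$ be the largest degree of a subsheaf, possibly zero, of $\Omega_Y|_C$.
\end{definition}

The main case is $Y=C$, where the condition is empty and $\kappa=\max(0,2g-2)/e$. Other $Y$ are needed only for part (2) of the main theorem. We now fix a test curve and restrict all bundles to $C$ without changing their names.

\subsection*{Slopes}
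For a coherent sheaf $F$ on $C$ and a real number $t>0$, set
\[ \deg_tF=\frac{\deg F}{e}+t\rk F,\qquad \nu_t(F)=\max_{F\twoheadrightarrow Q}(-\deg_tQ), \]
where $Q=0$ is allowed. On a finite cover of $C$ of degree $r$ we use the same definitions with $re$ in place of $e$. If $F$ is a bundle whose Harder--Narasimhan slopes, with multiplicity, are $-t_le$, then $\nu_t(F)=\sum\max(0,t_l-t)$. Harder--Narasimhan filtrations commute with finite pullback, so $\deg_t$, $\nu_t$ and $\kappa$ are unchanged by passing to a cover. Two further properties are immediate from the definitions.
\begin{itemize}
\item If $F'\to F\to F''\to0$ is exact, then $\nu_t(F)\leq\nu_t(F')+\nu_t(F'')$.
\item If $E$ is a subsheaf of a nef bundle $F$, then $\deg_tE\leq\deg_tF$.
\end{itemize}
Let $K=\CC(C)$.

\begin{lemma}\label{lem-siegel}
Let $G$ be a bundle on $C$ with all slopes greater than $-te$. Then $G\otimes\overline K$ is spanned by line subbundles $L$, defined on finite covers of $C$, with $\deg_tL>0$.
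\end{lemma}

\begin{proof}
Let $P\to C$ be the bundle of lines in $G$, with tautological class $\xi=c_1(\OO_P(1))$ and fiber class $F$. Choose a rational number $\lambda$ with $\mu_{\max}(G^*)<\lambda<te$. Since $\mu_{\max}(\operatorname{Sym}^pG^*)=p\mu_{\max}(G^*)$, the class $\xi-\lambda F$ is not pseudoeffective. By \cite[Theorem 0.2]{BDPP}, it is negative on a covering family of curves in $P$. These curves are not contained in fibers, so they define line subbundles as required. The subbundles span because the curves cover $P$.
\end{proof}

\subsection*{Heights}
Let $Z$ be a subvariety of a projective space over $\overline K$. Choose a cover $C'\to C$ of degree $r$ over whose function field $Z$ is defined, and let $\mathcal Z\to C'$ be the closure of $Z$. With $H$ the hyperplane class, put
\[\Ht(Z)=\frac{H^{\dim Z+1}\cdot\mathcal Z}{re}\geq0.\]
A nonzero form $g\in S_j\otimes\overline K$ spans a line subbundle $L_g\subset S_j\otimes\OO_{C'}$ on some such cover, and we put $\Ht(g)=-\deg L_g/(re)$. The form defines a divisor of class $jH-c_1(L_g)$, and $H$ is nef. Hence, if $g$ does not vanish on $Z$, every component $Z'$ of $Z\cap V(g)$ satisfies
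\begin{equation}\label{eq-bezout}
\deg Z'\leq j\deg Z,\qquad \Ht(Z')\leq j\Ht(Z)+\Ht(g)\deg Z .
\end{equation}

The map $\gamma$ defines a point $x\in X(K)$ of height $1$. A \emph{$t$-relation} is a nonzero form $g$ over $\overline K$ with $g(x)=0$ and $\Ht(g)<t$. For example, each $f_i$ is a $t$-relation of height $0$. We write $dg$ for the differential of $g$ on the tangent space $T_x\PP^n$ over $\overline K$. A nonzero partial derivative of $g$ has height at most $\Ht(g)$.

\subsection*{Derivations}
The coefficients of the $f_i$ are algebraically independent, so we can choose derivations $\partial_b$ of the field $\CC$ dual to them. Let $\TT$ be the sheaf of derivations of $\OO_Y$ over $\QQ$ whose restriction to $\CC$ is an $\OO_Y$-linear combination of the $\partial_b$. For a form $g$ with coefficients in $\OO_Y$, let $\partial g$ be the form obtained by applying $\partial$ to its coefficients. Since $Y$ is smooth, derivations of $\CC$ extend locally to $\OO_Y$. We obtain an exact sequence
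\begin{equation}\label{eq-atiyah}
0\to T_Y\to\TT\to\bigoplus_{i=1}^k S_{d_i}\otimes\OO_Y\to0,\qquad \partial\mapsto(\partial f_1,\dots,\partial f_k).
\end{equation}
As $\PP^n$ is defined over $\QQ$, differentiating the affine coordinates of $\gamma$ gives a map $\TT\to\gamma^*T_{\PP^n}$, which we write as $\partial\mapsto\partial x$. For a local section $g$ of $M_j$, the chain rule gives
\begin{equation}\label{eq-chain}
(\partial g)(x)+dg(\partial x)=0 .
\end{equation}

\subsection*{Hilbert functions}
Let $h$ be the Hilbert function of an integral curve that spans a $\PP^s$ and is not a rational normal curve. Then $s\geq2$ and the degree is at least $s+1$. Castelnuovo's inequality \cite[Chapter 3]{Harris} gives $h(j)-h(j-1)\geq\min(s+1,\,j(s-1)+1)=s+1$ for $j\geq2$. Therefore
\begin{equation}\label{eq-castelnuovo}
h(j)\geq j(s+1)\qquad\text{for all } j\geq1.
\end{equation}

\section{Deformations of curves and their relations}\label{sec-basic}

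In this section we bound the genus of a curve in terms of the relations that cut out its tangent directions.

The bundle $M_j$ is a subbundle of a trivial bundle and has degree $-je$. Its slopes are therefore $-t_{j,l}\,e$ with $t_{j,l}\geq0$ and $\sum_lt_{j,l}=j$. Fix $t>0$. Let $\II_j\subset M_j$ be the part of the Harder--Narasimhan filtration with slopes greater than $-te$. Every $t$-relation of degree $j$ lies in $\II_j\otimes\overline K$, and by Lemma \ref{lem-siegel} these relations span it. The quotient
\[E_j=(S_j\otimes\OO_C)/\II_j\]
is a globally generated bundle. Define
\[ \Phi_j=\Phi_j(t)=\sum_l\min(t,t_{j,l})=j-\nu_t(M_j),\qquad \Psi_j=\Phi_j+t=\deg_tE_j .\]
In particular $t\rk E_j\leq\Psi_j$. We write $s=\rk E_1-1$, so that $\deg E_1=(\Phi_1-st)e$ and $st\leq\Phi_1$.

A degree zero subbundle of a trivial bundle is constant. Hence, for sufficiently small $t$ and all $j\leq D$, the bundle $\II_j$ is the constant bundle of forms vanishing on $\gamma(C)$. In that case $\Psi_j=t\,h(j)$, where $h$ is the Hilbert function of $\gamma(C)$.

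\begin{lemma}\label{lem-super}
We have $\Phi_{i+j}\geq\Phi_i+\Phi_j$.
\end{lemma}

\begin{proof}
This is a form of the base point free pencil trick. Choose $p\in S_j$ and $q\in S_i$ with no common zero on $C$, and let $U=pS_i+qS_j\subset S_{i+j}$. Since $U$ generates $\OO(i+j)$, the quotient of $M_{i+j}$ by $M'=M_{i+j}\cap(U\otimes\OO_C)$ is trivial.

Suppose that $pu+qv$ vanishes at a point of $C$. After subtracting a multiple of $(q,-p)$ from $(u,v)$, we may assume that both $u$ and $v$ vanish there. Thus $(u,v)\mapsto pu+qv$ maps $M_i\oplus M_j$ onto $M'$. It follows that $\nu_t(M_{i+j})\leq\nu_t(M_i)+\nu_t(M_j)$.
\end{proof}

Let $F$ be a nef bundle on a finite cover of $C$, and let $T\subset T_x\PP^n$ be a subspace over $\overline K$. We say that a map $\varphi:\TT\to F$ on this cover \emph{cuts out} $T$ if $\partial x\in T$ for every $\partial$ in the kernel of $\varphi\otimes\overline K$. A direct sum of such maps cuts out the intersection of the corresponding subspaces.

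\begin{theorem}\label{thm-basic}
Suppose that $\varphi:\TT\to F$ cuts out $T$. Let $B\subset\{1,\dots,k\}$ be such that the $df_i|_T$ with $i\in B$ span the same space as all the $df_i|_T$. Then
\[ \sum_{i\notin B}\Psi_{d_i}\leq\deg_tF+\kappa .\]
If $\varphi(T_Y)=0$, then the term $\kappa$ may be omitted.
\end{theorem}

Note that $B$ can always be chosen with at most $\dim T$ elements.

\begin{proof}
We work on the cover. Let $\overline F$ be the quotient of $F$ by the saturation of $\varphi(T_Y)$. It is nef. The dual of $\varphi(T_Y)$ is a subsheaf of $\Omega_Y$, so $\deg_t\overline F\leq\deg_tF+\kappa$. By \eqref{eq-atiyah}, the map $\varphi$ induces a map
\[ \psi:\bigoplus_{i\notin B}S_{d_i}\otimes\OO\to\overline F .\]
Its image $E$ satisfies $\deg_tE\leq\deg_t\overline F$.

Let $(u_i)_{i\notin B}$ be a rational section of $\ker\psi$. It lifts to a rational section $\partial$ of $\TT$ with $\varphi(\partial)=0$, with $\partial f_i=u_i$ for $i\notin B$, and with $\partial f_i=0$ for $i\in B$. Then $\partial x\in T$, and \eqref{eq-chain} gives $df_i(\partial x)=0$ for $i\in B$. By the choice of $B$, we have $df_i(\partial x)=0$ for every $i$. Using \eqref{eq-chain} again, we get $u_i(x)=0$ for all $i\notin B$.

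Consequently, evaluation at $x$ factors through a surjection $E\to\bigoplus_{i\notin B}\OO(d_i)$. Its kernel is a quotient of $\bigoplus_{i\notin B}M_{d_i}$. Hence
\[ \deg_tE\geq\sum_{i\notin B}\big(d_i+t-\nu_t(M_{d_i})\big)=\sum_{i\notin B}\Psi_{d_i}. \]
If $\varphi(T_Y)=0$, then $\overline F=F$, which gives the last assertion.
\end{proof}

The next lemma provides the maps to which we will apply the theorem. Let $T_1\subset T_x\PP^n$ be the $s$-dimensional subspace on which the differentials of all elements of $\II_1$ vanish.

\begin{lemma}\label{lem-cut}
\begin{enumerate}
\item The space $T_1$ is cut out by a map to a bundle $F$ with
\[ \deg_tF=(n-s)\Psi_1+(s+1)(\Phi_1-st)\leq(n+1)\Psi_1 .\]
\item If $g$ is a $t$-relation of degree $j\leq D$, then $\ker dg$ is cut out by a map to a bundle $F$ with $\deg_tF\leq2\Psi_j$.
\item Given a line in $T_x\PP^n$, some hyperplane not containing it is cut out by a map to a bundle $F$ with $\deg_tF=2+t$.
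\end{enumerate}
If $Y=C$ and $t$ is sufficiently small, then the maps in (1) and (2) vanish on $T_Y$.
\end{lemma}

\begin{proof}
For $j\leq D$, the subbundle $\II_j$ extends to $Y$. The class of $\partial g$ modulo $\II_j$ is linear over $\OO_Y$ both in $\partial\in\TT$ and in $g\in\II_j$. We obtain a second fundamental form
\[ \varphi_j:\TT\to\II_j^*\otimes E_j .\]
By \eqref{eq-chain}, composing it with $E_j\to\OO(j)$ gives $\partial\mapsto(g\mapsto-dg(\partial x))$. This identity of bundle maps persists on any cover of $C$. If $Y=C$ and $\II_j$ is constant, then $\varphi_j$ vanishes on $T_Y$.

For (1), take $\varphi_1$. Its target is globally generated, and $\II_1^*$ has rank $n-s$ and degree $\deg E_1$. For (2), compose $\varphi_j$ with the projection to the globally generated bundle $L_g^*\otimes E_j$. We have
\[\deg_t(L_g^*\otimes E_j)=\Psi_j+\Ht(g)\rk E_j\leq2\Psi_j.\]
For (3), compose $\TT\to\gamma^*T_{\PP^n}$ with the differential $\gamma^*T_{\PP^n}\to\OO(2)$ of a general linear projection to $\PP^1$ defined over $\CC$.
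\end{proof}

The next two sections establish the following property, from which we will deduce the main theorem.

\begin{definition}
We say that $X$ has a \emph{gap} if there are an integer $1\leq J\leq D$ and real numbers $\theta_0,c>0$ such that:
\begin{enumerate}
\item[(G1)] every integral curve in $X$ whose Hilbert function satisfies $h(J)\leq1+J\theta_0$ is a rational normal curve;
\item[(G2)] for every test curve and every $t>0$ with $\Phi_J(t)=J\theta_0t$, we have $\kappa\geq ct$.
\end{enumerate}
\end{definition}

\section{Complete intersections of hypersurfaces of low degree}\label{sec-low}

When the equations have low degree, we can afford to discard $s$ of them, and linear relations are enough.

\begin{proposition}\label{prop-linear}
For every test curve and every $t>0$,
\[ \kappa\geq\big(a+1-s(D-1)\big)\Phi_1-(s+1)(\Phi_1-st)-mt .\]
In particular, $\kappa\geq(a-sD)\Phi_1-mt$.
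\end{proposition}

\begin{proof}
Apply Theorem \ref{thm-basic} to the map in Lemma \ref{lem-cut}(1), with $|B|\leq s$. By Lemma \ref{lem-super}, $\Psi_{d_i}\geq d_i\Phi_1+t$. Hence
\[ d\Phi_1+kt-s(D\Phi_1+t)\leq(n-s)(\Phi_1+t)+(s+1)(\Phi_1-st)+\kappa, \]
which rearranges to the first inequality. The second follows from $\Phi_1-st\leq\Phi_1$.
\end{proof}

Since $M_1=\gamma^*\Omega_{\PP^n}(1)$, this proves the second theorem of the introduction.

\begin{proposition}\label{prop-low}
If $a>2\sqrt{(D-1)m}$, then $X$ has a gap.
\end{proposition}

\begin{proof}
Take $J=1$ and $\theta_0=a/(2D-2)$.

Suppose that an integral curve in $X$ spans a $\PP^s$ with $s\leq\theta_0$ and is not a rational normal curve. Let $Y=C$ be its normalization and take $t$ sufficiently small. Theorem \ref{thm-basic} and Lemma \ref{lem-cut}(1) give $\sum_{i\notin B}h(d_i)\leq(n-s)(s+1)$ with $|B|\leq s$. By \eqref{eq-castelnuovo}, we get $d-sD\leq n-s$. Thus $a+1\leq s(D-1)\leq a/2$, which is absurd. This proves (G1).

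Now suppose that $\Phi_1=\theta_0t$, so that $s\leq\theta_0$. Proposition \ref{prop-linear} gives
\begin{align*}
\kappa/t&\geq a\theta_0-s(D-2)\theta_0-s(2\theta_0-s)-m\\
&\geq a\theta_0-(D-1)\theta_0^2-m=\frac{a^2}{4(D-1)}-m>0 .
\end{align*}
This proves (G2).
\end{proof}

\section{Complete intersections of arbitrary multidegree}\label{sec-all}

Discarding $s$ equations of large degree loses too much. We therefore first cut down $T_1$ using nonlinear relations. The following lemma shows that suitable relations exist in low degree.

\begin{lemma}\label{lem-relations}
\begin{enumerate}
\item If $U\subset S_j$ is a subspace with $\dim U>\Psi_j/t$, then $U\otimes\overline K$ contains a $t$-relation.
\item Let $T\subset T_x\PP^n$ have dimension $\tau$. If $dg|_T=0$ for all $t$-relations $g$ of degree at most $j$, then $\binom{\tau+j}{j}\leq\Psi_j/t$.
\end{enumerate}
\end{lemma}

\begin{proof}
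The kernel $G$ of $U\otimes\OO_C\to E_j$ lies in $M_j$ and satisfies $\deg_tG\geq t\dim U-\Psi_j>0$. Its maximal destabilizing subbundle thus has slope greater than $-te$, and Lemma \ref{lem-siegel} gives (1).

For (2), choose general linear forms $y_0,\dots,y_\tau$ over $\CC$. The projection to $\PP^\tau$ is defined at $x$, and its differential is an isomorphism on $T$. If the inequality fails, then by (1) there is a $t$-relation of degree $j$ in $y_0,\dots,y_\tau$. Let $g$ be a $t$-relation of least degree in these variables. Since $g(x)=0$ and $dg|_T=0$, all the $\partial g/\partial y_l$ vanish at $x$. One of them is nonzero, and it is a $t$-relation of smaller degree. This is a contradiction.
\end{proof}

Lemma \ref{lem-relations} will not let us remove the last tangent direction. The next lemma explains where that direction comes from.

\begin{lemma}\label{lem-slow}
Let $\delta\geq1$ be an integer with $\binom{\delta+2}{2}>\Psi_\delta/t$ and $3\delta^2t<1$. Then $x$ lies on an integral curve $Z\subset\PP^n_{\overline K}$ with $\deg Z\leq\delta$ and $\Ht(Z)<t$.
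\end{lemma}

\begin{proof}
By Lemma \ref{lem-relations}(1), there is a $t$-relation of degree $\delta$ in any three independent linear forms over $\CC$. Choose general coordinates $y_0,\dots,y_n$ over $\CC$. For $l\geq1$, the projection $x^{(l)}$ of $x$ to the $\PP^l$ with coordinates $y_0,\dots,y_l$ has height $1$. We construct by induction an integral curve $Z_l\subset\PP^l$ through $x^{(l)}$ with degree at most $\delta$ and height less than $t$, starting from $Z_1=\PP^1$.

The cone over $Z_l$ in $\PP^{l+1}$ contains $x^{(l+1)}$ and has the same degree and height as $Z_l$. Take a $t$-relation $g$ of degree $\delta$ in $y_{l+1}$ and two general linear combinations of $y_0,\dots,y_l$. The cone dominates the corresponding plane, so $g$ does not vanish on it. Let $Z_{l+1}$ be a component through $x^{(l+1)}$ of its intersection with $V(g)$. By \eqref{eq-bezout}, this curve has degree at most $\delta^2$ and height at most $2\delta t$.

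Next take a general projection $\PP^{l+1}\dashrightarrow\PP^2$ defined over $\CC$. It is birational on $Z_{l+1}$. Its center has codimension $3$ and so misses the image in $\PP^{l+1}$ of the surface $\mathcal Z_{l+1}$. The projection therefore preserves the degree and height of $Z_{l+1}$. Let $g'$ be a $t$-relation of degree $\delta$ in the three forms defining it. If $g'$ did not vanish on $Z_{l+1}$, then \eqref{eq-bezout} would give $1=\Ht(x^{(l+1)})\leq3\delta^2t$. Hence the image of $Z_{l+1}$ is a component of the plane curve $V(g')$. It has degree at most $\delta$ and height at most $\Ht(g')<t$.
\end{proof}

For the rest of this section, put $b=\sqrt n$ and assume that $n+220b\leq d\leq2n$. In particular $b\geq220$. We define $J$ and $w$ according to the following cases.
\begin{enumerate}
\item[(A)] If $D\geq78b$, let $J=D$ and $w=78b$.
\item[(B)] If $D<78b$ and $\sum_{d_i\geq\sqrt b}d_i\geq186b$, let $J=\lceil\sqrt b\,\rceil$ and $w=30b$.
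\item[(C)] Otherwise, let $J=2$ and $w=30b$.
\end{enumerate}
In every case $J\leq D$. If $\Phi_J=J\theta t$, then Lemma \ref{lem-super} gives
\begin{equation}\label{eq-compare}
s\leq\theta,\qquad \Psi_j\leq(1+2j\theta)t\ \text{ for } j\leq J,\qquad \Phi_j\geq j\theta t/2\ \text{ for } j\geq J .
\end{equation}

\begin{proposition}\label{prop-cost}
Suppose that $\Phi_J=J\theta t$ with $1\leq\theta\leq b/6$. Then there is a set $B\subset\{1,\dots,k\}$ such that
\begin{equation}\label{eq-weights}
\sum_{i\notin B}d_i\geq n+1+w,\qquad \sum_{i\notin B,\ d_i\geq J}d_i\geq w,
\end{equation}
and
\begin{equation}\label{eq-cost}
\sum_{i\notin B}\Psi_{d_i}\leq(n+1)\Psi_1+42\theta^2t+\eta+\kappa .
\end{equation}
Here $\eta=(4n+1)t$ in case (A) and $\eta=0$ otherwise. If $Y=C$ and $t$ is sufficiently small, then $\eta$ and $\kappa$ may be omitted.
\end{proposition}

\begin{proof}
Start with $T=T_1$ and repeat the following step while it is possible. If $\tau=\dim T\geq2$ and some $t$-relation of degree at most $J$ has nonzero differential on $T$, choose such a relation $g_\tau$ of least degree $j_\tau$, and replace $T$ by $T\cap\ker dg_\tau$.

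We have $j_\tau\geq2$. Put $i=j_\tau-1$. By Vandermonde's identity, Lemma \ref{lem-relations}(2) and \eqref{eq-compare},
\[ 1+\binom\tau2\binom i2\leq\binom{\tau+i}{i}\leq1+2i\theta,\qquad\text{so}\qquad j_\tau\leq2+\frac{8\theta}{\tau(\tau-1)} .\]
There are at most $s\leq\theta$ steps, so $\sum j_\tau\leq10\theta$ and
\[ \sum2\Psi_{j_\tau}\leq(2\theta+40\theta^2)t\leq42\theta^2t .\]
By Lemma \ref{lem-cut}, the final space $T$ is cut out by a map to a bundle $F$ with $\deg_tF\leq(n+1)\Psi_1+42\theta^2t$. Now let $\tau$ denote the dimension of this final space. If $\tau\geq2$, then the differentials of all $t$-relations of degree at most $J$ vanish on $T$, and Lemma \ref{lem-relations}(2) gives
\begin{equation}\label{eq-tau}
\binom{\tau+J}{J}\leq1+J\theta .
\end{equation}

In cases (B) and (C), apply Theorem \ref{thm-basic} with $|B|\leq\tau$ to get \eqref{eq-cost}. In case (B), we have $\binom{3+J}{3}>1+J^3/6\geq1+J\theta$, so $\tau\leq2$ by \eqref{eq-tau}. Thus $\sum_{i\in B}d_i\leq156b$, which implies \eqref{eq-weights}. In case (C), \eqref{eq-tau} gives $\tau\leq\sqrt b$. Thus $\sum_{i\in B}d_i\leq186b+\tau\sqrt b\leq187b$. Since every $d_i$ is at least $J=2$, \eqref{eq-weights} follows again.

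In case (A) we take $B=\emptyset$, so \eqref{eq-weights} is clear. The $f_i$ are $t$-relations of degree at most $J$. Hence all $df_i$ vanish on $T$ if $\tau\neq1$, and Theorem \ref{thm-basic} applies. Suppose that $\tau=1$. If $t\geq1/(2n)$, we use Lemma \ref{lem-cut}(3) to reduce $T$ to zero. This increases $\deg_tF$ by $2+t\leq\eta$, and Theorem \ref{thm-basic} again applies.

Finally, suppose that $\tau=1$ and $t<1/(2n)$. Put $\delta=\lfloor4\theta\rfloor\leq J$. Then $\binom{\delta+2}2>1+2\delta\theta\geq\Psi_\delta/t$ and $3\delta^2t<1$, so Lemma \ref{lem-slow} provides a curve $Z$ through $x$. By \eqref{eq-bezout}, a form $g$ of degree $j$ that vanishes at $x$ vanishes on $Z$ whenever $jt+\delta\Ht(g)<1$. This applies to the $f_i$, because $d_i\leq2n$. It also applies to the $g_\tau$ and to the linear $t$-relations, because their degrees are at most $2+4\theta$ and $(2+8\theta)t<1$. The nonzero space $T_xZ$ is therefore contained in the line $T$, so it equals $T$, and all $df_i$ vanish on it. Theorem \ref{thm-basic} gives \eqref{eq-cost} without the term $\eta$.

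The last assertion follows from the last assertions of Theorem \ref{thm-basic} and Lemma \ref{lem-cut}.
\end{proof}

\begin{proposition}\label{prop-all}
If $n+220\sqrt n\leq d\leq2n$, then $X$ has a gap.
\end{proposition}

\begin{proof}
Take $J$ as above and $\theta_0=b/6$. Given $B$ satisfying \eqref{eq-weights}, choose real numbers $0\leq w_i\leq d_i$ for $i\notin B$ with $\sum w_i=w$ and with $w_i=0$ when $d_i<J$. Then $\sum_{i\notin B}(d_i-w_i)\geq n+1$.

Suppose that an integral curve in $X$ with $h(J)\leq1+J\theta_0$ is not a rational normal curve. Let $Y=C$ be its normalization, take $t$ sufficiently small, and put $\theta=(h(J)-1)/J$. Then $\Phi_J=J\theta t$ and $1\leq s\leq\theta\leq\theta_0$, so Proposition \ref{prop-cost} applies. By \eqref{eq-castelnuovo} and \eqref{eq-compare},
\[h(d_i)\geq(d_i-w_i)(s+1)+w_i\theta/2 .\]
Since $\Psi_1=(s+1)t$, inequality \eqref{eq-cost} gives $w\theta/2\leq42\theta^2$. Hence $\theta\geq30b/84>\theta_0$, a contradiction. This proves (G1).

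Now take any test curve and any $t$ with $\Phi_J=J\theta_0t$. By Lemma \ref{lem-super} and \eqref{eq-compare},
\[\Psi_{d_i}\geq(d_i-w_i)\Phi_1+w_i\theta_0t/2.\]
Thus \eqref{eq-cost} gives, in each of the three cases,
\[ \frac\kappa t\geq\frac{w\theta_0}2-(n+1)-42\theta_0^2-\frac\eta t\geq\frac n3-2>0 .\]
This proves (G2).
\end{proof}

\section{Rational curves and subvarieties that are not of general type}\label{sec-final}

We first remove the parameter $t$ from (G2).

\begin{lemma}\label{lem-final}
Assume that $X$ has a gap, and let $V\subset X$ be a subvariety. There is an $\epsilon_V>0$ with the following property. If a test curve has $\gamma(C)\subset V$, and a general point of $\gamma(C)$ lies on no rational curve in $V$, then $\kappa\geq\epsilon_V$.
\end{lemma}

\begin{proof}
Choose $D'\geq D$ such that $V$ is defined by forms of degree at most $D'$. The curve $\gamma(C)$ is not rational, so (G1) gives $h(J)-1>J\theta_0$. The continuous function $\Phi_J(t)/t$ equals $h(J)-1$ for small $t$ and tends to $0$ as $t\to\infty$. Hence there is a $t$ with $\Phi_J(t)=J\theta_0t$. By (G2), it is enough to show that $t>1/(nD'^{\,n})$.

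Suppose not. Start with $Z=\PP^n_{\overline K}$. As long as some $t$-relation of degree at most $D'$ does not vanish on $Z$, intersect $Z$ with its zero locus and keep a component through $x$. The process stops after $r\leq n$ steps, and \eqref{eq-bezout} gives $\Ht(Z)\leq rD'^{\,r-1}t<1$. Since $\Ht(x)=1$, the variety $Z$ has positive dimension. Both $\II_J$ and the equations of $V$ vanish on $Z$.

Specializing to a general point $p\in C$, we find an integral curve in $V$ through $\gamma(p)$ on which the fiber of $\II_J$ at $p$ vanishes. Its Hilbert function in degree $J$ is at most $\rk E_J\leq1+J\theta_0$. By (G1) it is rational, contrary to the hypothesis.
\end{proof}

\begin{proof}[Proof of the main theorem]
If $d>2n$, then $a-m\geq1$. For $t>1$ we have $s=0$ and $\Phi_1=1$. Letting $t$ decrease to $1$ in Proposition \ref{prop-linear} therefore gives $\kappa\geq1$ for every test curve. In this range, which is covered by Ein's theorem, $X$ has no rational curves and the conclusion of Lemma \ref{lem-final} holds with $\epsilon_V=1$. In all other cases $X$ has a gap, by Proposition \ref{prop-low} or \ref{prop-all}.

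(1) We may assume that $X$ has a gap. The normalization of a rational curve is a test curve with $\kappa=0$. By (G2), the function $\Phi_J(t)/t$ never takes the value $J\theta_0$. By continuity, $h(J)-1<J\theta_0$, so the curve is a rational normal curve by (G1).

The pairs consisting of a rational normal curve of degree $e$ and a tuple of equations vanishing on it form a smooth variety over $\QQ$. Its projection to the space of equations is smooth above $(f_1,\dots,f_k)$, by generic smoothness. Since rational normal curves are projectively normal, the map
\[H^0(N_{C/\PP^n})\to\bigoplus H^0(\OO_C(d_i))\]
is surjective for every such $C\subset X$. As $H^1(N_{C/\PP^n})=0$, we get $H^1(N_{C/X})=0$. Hence $h^0(N_{C/X})=m-3-ae\geq0$.

(3) Limits of rational curves are unions of rational curves, and by (1) the degrees are bounded. Hence the union of the rational curves in any subvariety of $X$ is closed. Apply Lemma \ref{lem-final} with $V=X$ to the normalization of a curve not contained in $R$.

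(2) Let $V\subset X$ be a subvariety of dimension $\ell\geq1$ that is not covered by rational curves. Let $\widetilde V$ be a resolution and $H$ the pullback of the hyperplane class. Fix a rational number $0<\epsilon<\epsilon_V/\ell$. Since $\widetilde V$ is not uniruled, $K_{\widetilde V}$ is pseudoeffective \cite{BDPP}, so $K_{\widetilde V}+\epsilon H$ is big. By \cite[Theorem 1.2]{BCHM}, applied to a klt boundary $\QQ$-linearly equivalent to $\epsilon H$, it has a log canonical model $\overline Y$. Thus $\overline Y$ is normal and projective, and an open set $Y\subset\overline Y$ with complement of codimension at least $2$ is identified with an open subset of $\widetilde V$. The pushforward $A$ of $K_{\widetilde V}+\epsilon H$ is ample, and $K_{\widetilde V}+\epsilon H-A$ is effective after pulling back to a common resolution.

Shrinking $Y$ in codimension $2$, we may assume that the Harder--Narasimhan filtrations of $M_1,\dots,M_D$ with respect to $A$ are filtrations by subbundles. Let $C\subset Y$ be the intersection of $\ell-1$ general members of a sufficiently large multiple of $A$. Semistable sheaves stay semistable on such a curve \cite{Flenner}, so $C$ is a test curve. Since $\overline Y$ is not uniruled, $\Omega_Y|_C$ is nef by Miyaoka's theorem \cite{Miyaoka}. Hence $\kappa e=K_Y\cdot C\leq A\cdot C$.

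Lemma \ref{lem-final} now gives, on the common resolution,
\[ A^\ell\geq\epsilon_V\,H\cdot A^{\ell-1}>\ell\,(\epsilon H)\cdot A^{\ell-1}. \]
Both $A$ and $\epsilon H$ are nef, so Siu's criterion \cite[Theorem 2.2.15]{Lazarsfeld} shows that $A-\epsilon H$ is big. Therefore $K_{\widetilde V}$ is big.
\end{proof}

\end{document}
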